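\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\Sp}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\sm}{\mathrm{sm}}
\begin{document}

\title{Log terminal singularities as small contractions of smooth stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex variety with klt singularities has a small resolution by a smooth Artin stack. The stack is obtained from the smooth locus by adding a substack of codimension at least two, and every valuation centered on the variety lifts to it. Among $\Q$--Gorenstein varieties this property characterizes klt singularities. More generally, a pair with standard coefficients is klt exactly when the root stack over its simple normal crossings locus extends in this way.
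\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a normal complex variety and let $\Delta=\sum_i(1-1/b_i)D_i$ be a divisor with standard coefficients, possibly zero, such that $K_X+\Delta$ is $\Q$--Cartier. Over the open set $U$ where $X$ is smooth and $\sum D_i$ has simple normal crossings, Matsuki and Olsson constructed a smooth Deligne--Mumford stack $\mc U\to U$, now called the root stack (\cite{M-O}, 4.1). We prove that $(X,\Delta)$ is klt if and only if $\mc U$ can be continued over all of $X$ with no singularities and no new divisors. This means that there is a smooth Artin stack of finite type $\pi:\mc X\to X$ such that $\pi^{-1}(U)=\mc U$, the complement of $\mc U$ has codimension at least $2$, and every valuation centered on $X$ lifts to $\mc X$ after a field extension (see (\ref{main}) and (\ref{converse})). We call $\mc X$ a \emph{small resolution}. The result is new already for $\Delta=0$, where $\mc U$ is the smooth locus of $X$.

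The motivation is the closing remark of (\cite{M-O}, 5.2), which asks whether the singularities of the Minimal Model Program (MMP) arise only on passing from smooth stacks to their moduli spaces. For good moduli spaces this is false. The good moduli space of a smooth stack with affine diagonal is \'etale locally a reductive quotient of a representation (\cite{A-H-R}), so only countably many singularities occur, whereas the cones over smooth cubic threefolds appear in the MMP and have moduli. Small resolutions by stacks were known for special classes, such as quotient singularities (\cite{Vis}, 2.8) and toroidal singularities (\cite{Sat}). The closest general result is due to Satriano and Usatine, who characterize klt singularities by the existence of a \emph{crepant} resolution by a smooth Artin stack (\cite{S-U1}, 1.1, and \cite{S-U2}, 1.4). Landi has used it to prove the semicontinuity of minimal log discrepancies (\cite{Lan}). Those resolutions allow exceptional divisors. Ours have none, so for $\Delta=0$ the stack has the same divisors, reflexive sheaves and \'etale covers as the smooth locus of $X$. It follows that the question of Matsuki and Olsson has a positive answer for categorical moduli spaces. In fact all the models in a run of the MMP are moduli spaces of open substacks of a single smooth stack (\ref{mmp}). The price is that $\mc X$ has weaker separation properties than the stacks of \cite{S-U1}; see (\ref{last}).

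In section 2 we show that arcs with sufficiently divisible contact can be deformed off a klt singularity. Here we use a recent theorem of Z.~Xu on rational curves, stated in (\ref{xu}), and we adapt to arcs his method of descending curves along an MMP (\cite{Xu}; see also \cite{C-T}). In section 3 we deduce a form of local uniformization in which no divisor is mapped to the singular locus. In section 4 we turn each uniformizing chart into a smooth stack. In section 5 we glue these stacks and prove the converse.

\medskip
\noindent\emph{Conventions.} We work over $\C$. An open set is \emph{big} if its complement has codimension at least $2$. A \emph{valuation of} a variety $X$ is a valuation ring $V$ of $\C(X)$ having a center on $X$. It \emph{lifts} to a stack $\mc Y$ over $X$ if there is an $X$--morphism $\Sp V'\to\mc Y$ for some valuation ring $V'$ dominating $V$, possibly in a larger field. Such lifts always exist along proper surjections and along faithfully flat morphisms.

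\section{Moving arcs off the singular locus}

In sections 2--4, $X$ is an affine klt variety of dimension $n\geq2$. Fix a finite birational morphism $\nu:X\to X_0$ onto a hypersurface $F(x_1,\dots,x_n,y)=0$, with $F$ irreducible and monic in $y$, and put $\delta=\partial F/\partial y$. Where $\delta\neq0$ the hypersurface is smooth and $\nu$ is an isomorphism. So the set $Z_0:=\nu(\Sing X)$, which has codimension at least $2$, lies in $\{\delta=0\}$.

We use finite dimensional models of the arc space in the style of Drinfeld (\cite{Dri}). For $d\geq0$, let $M_d$ be the functor whose $A$--points are the pairs $(q,f)$, where $q\in A[z]$ is monic of degree $d$, $f\in X_0(A[z]/(q^3))$, and $\delta(f)$ generates the ideal $(q)$. It is a locally closed subscheme of an affine space: that $\delta(f)=q\alpha$ for some $\alpha$ is a closed condition, and that $\alpha$ is invertible modulo $q^2$ is an open one. Let $M_d^\circ$ be the open set where $f(\{q=0\})$ misses $Z_0$, and let $M_d^+$ be its closure.

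\begin{defn}
An \emph{arc} in an $X$--scheme $Y$ is a morphism $\gamma:\Sp K[[z]]\to Y$ with $\delta(\gamma)\neq0$, where $K\supset\C$ is algebraically closed. Its \emph{center} is $\gamma(0)$. If $\delta(\gamma)$ has order $d$, then $z^d$ and the image of $\gamma$ in $X_0$ modulo $z^{3d}$ define a point $[\gamma]\in M_d(K)$. We call $\gamma$ \emph{movable} if $[\gamma]$ lies in $M_d^+$.
\end{defn}

\begin{thm}\label{arcs}
Let $Y\to X$ be a projective log resolution with reduced exceptional divisor $E$. There are an integer $N>0$ and a closed set $B\subset Y$ of codimension at least $2$ such that every arc in $Y$ with center outside $B$, and with order along $E$ divisible by $N$, is movable.
\end{thm}

The proof uses the following theorem and a specialization lemma.

\begin{thm}[\cite{Xu}, 3.1]\label{xu}
Let $(G,\Theta)$ be a projective dlt pair of positive dimension, with $\Theta=\sum(1-1/m_i)P_i+\sum Q_j$. Suppose that $\sum Q_j$ is $\Q$--Cartier and that $-(K_G+\Theta)$ is nef and big. Let $\mc G$ be the root stack over the simple normal crossings locus, with order $m_i$ along $P_i$ and any prescribed orders along the $Q_j$. Then there is a morphism $\psi:\PP^1\to\mc G$, nonconstant as a map to $G$, such that $\psi^*T_{\mc G}$ is globally generated. It can be chosen to avoid any given closed set of codimension at least $2$.
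\end{thm}

Let $A=K[[a_1,\dots,a_r]]$, and let $\Gamma\in X(A[[z]])$ reduce modulo $(a_1,\dots,a_r)$ to an arc $\gamma$. By Weierstrass preparation, $\delta(\Gamma)$ is a unit times a distinguished polynomial $q\in A[z]$, of degree $d$ say. We get a point $[\Gamma]=(q,\nu\Gamma \bmod q^3)\in M_d(A)$ specializing to $[\gamma]$. Let $\Omega$ be an algebraic closure of the fraction field of $A$. For each root $c\in\Omega$ of $q$, the homomorphism
\[
A[[z]]\longrightarrow\varprojlim_j A[z]/(q^j)\longrightarrow\Omega[[z-c]]
\]
defines an arc $\Gamma_c$ in $X$. We call these arcs the \emph{branches} of $\Gamma$. The closed point of $\Sp\Omega[[z-c]]$ maps to a height one prime of $A[[z]]$, and the generic point maps to the generic point.

\begin{lem}\label{spec}
If every branch of $\Gamma$ is movable, then $[\Gamma]$ maps $\Sp A$ into $M_d^+$. In particular $\gamma$ is movable.
\end{lem}
\begin{proof}
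Write $q=\prod_c(z-c)^{d_c}$ over $\Omega$. Translation of $z$ acts on $M_{d_c}$ and preserves $M_{d_c}^\circ$, hence also $M_{d_c}^+$. On the open subset of $\prod_cM_{d_c}$ where the polynomials are pairwise coprime, the Chinese remainder theorem defines a morphism to $M_d$. It sends points of $\prod M_{d_c}^\circ$ to $M_d^\circ$, and therefore points of $\prod M_{d_c}^+$ to $M_d^+$. The geometric generic point of $[\Gamma]$ is the image of the translates of the $[\Gamma_c]$.
\end{proof}

\begin{proof}[Proof of (\ref{arcs})]
Since $X$ is klt, $K_Y+E$ is $\Q$--linearly equivalent over $X$ to an effective divisor with support $E$. Hence there is a $(K_Y+E)$--MMP over $X$
\[
(Y,E)=(Y_0,E_0)\dashrightarrow\cdots\dashrightarrow(Y_s,E_s)
\]
of $\Q$--factorial dlt pairs, ending with $E_s=0$ and $Y_s\to X$ small (\cite{Bir}, 1.8). We prove the assertion for $(Y_j,E_j)$ by descending induction, requiring also that $B$ contain the singular loci of $Y_j$ and $E_j$.

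For $j=s$, take for $B$ the union of $\Sing Y_s$ and the preimage of $Z_0$. A flip is an isomorphism between big open sets, so the assertion passes through it. It remains to treat a divisorial contraction, which we write as $\rho:Y\to Y'$, dropping the index. Let $S$ be the contracted prime divisor and write $E=S+E'$. Let $N'$ and $B'$ be given for $Y'$, and let $B_1$ be the closure of $\rho^{-1}(B')-S$. Then $B_1\cap S$ has codimension at least $2$ in $S$.

\medskip
\noindent\emph{Rational curves in $S$.}
By adjunction and the structure of dlt pairs in codimension $2$ (\cite{Kol}, 3.35, 3.36, 4.16), $S$ is normal and $(S,\operatorname{Diff}_SE')$ is dlt. Moreover there is an open set $Y^\circ\subset Y-B_1$, meeting $S$ in a big open subset of $S$, such that at each point of $Y^\circ\cap S$ one of the following holds.

\noindent (a). The varieties $Y$, $S$, $E'$ are smooth, and $S$ meets $E'$ transversally. The different has coefficient $1$ along $S\cap E'$.

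\noindent (b). The point is not on $E'$, and $(Y,S)$ is \'etale locally the quotient of $(\A^n,\{x_1=0\})$ by some $\mu_m$, $m\geq1$, acting with weights $(r,1,0,\dots,0)$, where $r$ is prime to $m$. The different has coefficient $1-1/m$ along $x_2=0$.

Let $\mc Y\to Y^\circ$ be obtained from the canonical smooth stack (\cite{Vis}, 2.8) by taking the $N'$--th root along $E'$. The preimage $\mc S$ of $S$ is a smooth divisor in $\mc Y$. It is the root stack of $S\cap Y^\circ$ of order $N'$ in case (a) and of order $m$ in case (b).

Let $G$ be a connected component of a general fiber of $S\to\rho(S)$, and let $\Theta$ be the restriction of the different. The pair $(G,\Theta)$ is dlt, $\lfloor\Theta\rfloor=E'|_G$ is $\Q$--Cartier, and $-(K_G+\Theta)$ is ample. So (\ref{xu}) gives a curve $\psi:\PP^1\to\mc S\times_SG$ along which the tangent bundle is globally generated. The normal bundle of a general fiber is trivial, so $\psi^*T_{\mc S}$ is globally generated too. Since $-S$ is $\rho$--ample, $\psi^*\mc O(\mc S)$ has degree $-N_0<0$.

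Evaluation at $0$ is a smooth morphism $\underline{\operatorname{Hom}}(\PP^1,\mc S)\to\mc S$ near $\psi$, because $H^1(\psi^*T_{\mc S}(-1))=0$; the Hom--stack is algebraic by \cite{Ols}. Hence there is a dense open set $S^\bullet\subset S\cap Y^\circ$, disjoint from $E'$ and $\Sing Y$, each of whose geometric points is the value at $0$ of a curve with the same two properties. Put
\[
N=N'N_0,\qquad B=B_1\cup(S-S^\bullet).
\]
Let $\gamma$ be an arc as in the theorem. If its center is not in $S$, it is movable by induction. So suppose that $\gamma(0)\in S^\bullet$ and that $\gamma$ has order $e>0$ along $S$. As $N_0$ divides $e$, composing with a self--map of $\PP^1$ gives $\psi:\PP^1_K\to\mc S$ with $\psi(0)=\gamma(0)$, $\psi^*\mc O(\mc S)\simeq\mc O(-e)$, and $\psi^*T_{\mc S}$ globally generated.

\medskip
\noindent\emph{A surface containing $\gamma$.}
Let $\Sigma$ be the blow--up of the closed point of $\Sp K[[a,z]]$. Let $P\simeq\PP^1_K$ be the exceptional curve, and let $L\simeq\Sp K[[z]]$ be the strict transform of $a=0$, meeting $P$ at $0$. The divisors $eP$ and $\mc S$ define morphisms from $\Sigma$ and $\mc Y$ to $[\A^1/\mathbb G_m]$, the second of which is smooth. Thus
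\[
\mc Z:=\Sigma\times_{[\A^1/\mathbb G_m]}\mc Y\longrightarrow\Sigma
\]
is a smooth Deligne--Mumford stack over $\Sigma$, with relative tangent bundle $T_{\mc Y}(-\log\mc S)$. The arc $\gamma$ gives a section of $\mc Z$ over $L$. The curve $\psi$ and an isomorphism $\psi^*\mc O(\mc S)\simeq\mc O(eP)|_P$ give a section over $P$. We scale this isomorphism so that the two sections agree at $0$.

The bundle $\mc T=\psi^*T_{\mc Y}(-\log\mc S)$ is an extension of $\psi^*T_{\mc S}$ by $\mc O$, so it is globally generated. Suppose that the section has been extended to the thickening $jP$, compatibly with $\gamma$. The obstruction to extending it to $(j+1)P$ lies in $H^1(P,\mc T(j))=0$. The extensions form a torsor under $H^0(P,\mc T(j))$, which surjects onto the fiber at $0$, so one of them is again compatible with $\gamma$. We obtain a formal section along $P$. By (\cite{EGA}, III.5.4.1), the induced formal map to $Y^\circ$ comes from a morphism $\widetilde\Gamma:\Sigma\to Y^\circ$. Since $X$ is affine, this descends to a point $\Gamma\in X(K[[a,z]])$, which reduces to $\gamma$ modulo $a$.

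All closed points of $\Sigma$ lie on $P$, and on their complete local rings $\widetilde\Gamma$ lifts to $\mc Z$. It follows that $\widetilde\Gamma^{-1}(S)=P$ as sets, and that $\widetilde\Gamma^*E'$ is $N'$ times a divisor. The branches of $\Gamma$ factor through $\Sigma-P$. They therefore lift to arcs in $Y^\circ-S\subset Y'-B'$ whose order along $E'$ is divisible by $N'$. These are movable by induction, so $\gamma$ is movable by (\ref{spec}).
\end{proof}

\section{Uniformization in small charts}

\begin{defn}\label{chartdef}
A \emph{chart} for $X$ is a dominant morphism $\varphi:C\to X$ from a smooth affine variety of dimension $n$, together with a nonzero $g\in\mc O(C)$, such that $Z_C:=\varphi^{-1}(\Sing X)$ satisfies:

\noindent (i). $Z_C$ has codimension at least $2$ and lies in $\{g=0\}$.

\noindent (ii). $\varphi$ is \'etale at every point of $\{g=0\}-Z_C$.

\noindent (iii). The vector bundle $\varphi^*T_{X_\sm}$ on $C-Z_C$ is trivial.
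\end{defn}

\begin{thm}\label{unif}
There are finitely many charts for $X$ such that every valuation of $X$ lifts to one of them.
\end{thm}
\begin{proof}
Let $C\to X$ be any dominant morphism of varieties. By (\cite{R-G}, 5.2.2) there is a proper birational $X_1\to X$ such that the closure $\overline C\subset C\times_XX_1$ of the generic fiber is flat over $X_1$. A valuation lifts to $C$ exactly when its center on $X_1$ lies in the image of $\overline C$. This is an open condition in the Riemann--Zariski space of $X$, which is quasi--compact. So it suffices to find a chart for one valuation $V$. Every valuation of $X$ is a localization of one with residue field $\C$, so we assume that $V$ has residue field $\C$.

\medskip
\noindent\emph{Step 1: $V$ lifts to a smooth variety $C_1$ in which the preimage of $\Sing X$ has codimension at least $2$.}

Define $\widetilde M_d$ in the same way as $M_d$, with $zq^3$ in place of $q^3$. Evaluation at $z=0$ gives a morphism $\widetilde M_d\to X_0$. Over the open set $q(0)\neq0$, the scheme $\widetilde M_d$ is the product of $M_d$ with $X_0\cap\{\delta\neq0\}$. Let $\widetilde M_d^\circ$ be the part of this open set lying over $M_d^\circ$.

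Take $Y$, $E$, $N$, $B$ as in (\ref{arcs}). Choose parameters $y_1,\dots,y_n$ at the center of $V$ on $Y$ in which $E$ is a union of coordinate hyperplanes. Put $A=\C[[a_1,\dots,a_n]]$ and define $\kappa:\Sp A\to Y$ by $y_i=a_i^N$. This map is flat, and $V$ lifts to $\Sp A$. Choose $\lambda\in\C^n$ with $\delta(\kappa(\lambda z))\neq0$, and let
\[
\Gamma(a,z)=\kappa(a+\lambda z)\in Y(A[[z]]).
\]
Since $\Gamma$ is flat, its branches have centers outside $B$. Their orders along $E$ are divisible by $N$, so they are movable. Also $q(0)\neq0$, since $\delta(\kappa(a))\neq0$. By (\ref{spec}), the point $(q,\nu\Gamma\bmod zq^3)\in\widetilde M_d(A)$ factors through an irreducible component of the closure of $\widetilde M_d^\circ$. Its value at $z=0$ is $\nu\kappa$. Let $T$ be a resolution of this component. Then $V$ lifts to $T$ over $X_0$.

Represent the universal $f$ over $T$ by polynomials $(u,v)$ in $z$ of degree at most $3d$, where $v$ is the $y$--coordinate. Then $\delta(u,v)=q\alpha$ and $F(u,v)=zq^3\beta$, with $\alpha,\beta\in\mc O_T[z]$ and $\alpha(0)$ invertible. Taylor expansion gives
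\[
F(u,v+zq^2w)=zq^3\,\Psi(z,w),\qquad \Psi\equiv\beta+\alpha w \pmod{zq}.
\]
The subscheme $\{\Psi=0,\ \partial\Psi/\partial w\neq0\}$ of $T\times\A^2$ is \'etale over $T\times\A^1$, and it has the section $z=0$, $w=-\beta(0)/\alpha(0)$. Let $C_1$ be the connected component containing this section. Map $C_1$ to $X_0$ by $(u,v+zq^2w)$. On the section this is the evaluation map. Differentiating in $w$ shows that $\delta$ pulls back to $q\cdot\partial\Psi/\partial w$, which is nonzero, so the map lifts to $X$ by normality. As $\nu$ is birational and separated, $V$ lifts to $C_1$ over $X$.

The preimage of $Z_0$ in $C_1$ lies in $\{q=0\}$, where our map agrees with $f$. It is therefore quasi--finite over $T$, and empty over the dense open preimage of $\widetilde M_d^\circ$. So it has codimension at least $2$.

\medskip
\noindent\emph{Step 2: reduction to dimension $n$.}

Flatten $C_1\to X$ to $\overline C_1\to X_1$ as above. The fiber over the center of $V$ is a nonempty closed subscheme of $C_1$ of dimension $r=\dim C_1-n$. Choose a closed point at which this fiber is Cohen--Macaulay, and $r$ general functions on $C_1$ vanishing there. Near that point they cut out a smooth affine variety $C_0$ of dimension $n$, in which the preimage $Z$ of $\Sing X$ has dimension at most $n-2$. They form a regular sequence on the fiber, so their zero scheme in $\overline C_1$ is flat over $X_1$ at the chosen point (\cite{EGA}, IV.11.3.8). Hence $V$ lifts to $C_0$. We replace $V$ by an extension to $\C(C_0)$ having a center $c\in C_0$. Its residue field is still $\C$.

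\medskip
\noindent\emph{Step 3: construction of $g$.}

If $c\notin Z$, a small neighborhood of $c$ is a chart with $g=1$. Assume that $c\in Z$. The ring $V$ has finitely many primes $\mathfrak q$. Let $\xi_{\mathfrak q}\in C_0$ be their images, and let $\mathfrak p$ be the smallest prime with $\xi_{\mathfrak p}\in Z$. Choose a hypersurface $R\supset Z$ outside which $C_0\to X$ is \'etale.

Embed $C_0$ in an affine space and take a general linear projection $(t,z):C_0\to\A^{n-1}\times\A^1$. Then $(t,z)$ is \'etale at $c$, the map $t$ is finite on $R$, and
\begin{equation}\label{fiber}
\text{the geometric fiber of $t$ through $\xi_{\mathfrak q}$ meets $Z$ at most in $\xi_{\mathfrak q}$}
\end{equation}
for each $\mathfrak q$. The last property holds because the directions from $\xi_{\mathfrak q}$ to the other points of $Z$ form a set of dimension at most $n-2$.

Let $\mathfrak a\subset\C[t]$ be the ideal of $t(Z)$. We consider projective birational morphisms $T\to\A^{n-1}$ which are isomorphisms outside $t(Z)$, with $T$ smooth and $\mathfrak a\mc O_T$ invertible. To \emph{enlarge} $T$ is to replace it by another such model dominating it. Let $A\subset V$ be the local ring of $T$ at the center of $V$, and let $h$ generate $\mathfrak aA$. Note that $h\in\mathfrak p$. We use the following observation.

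\smallskip
\noindent $(*)$ \emph{Let $a,b\in A$, and suppose that $b$ divides both $a$ and $h^k$ in $V$. Then the same holds in $A$ after enlarging $T$.}
\smallskip

\noindent Indeed, by Hironaka's theorem we can make $(a,b,h^k)$ invertible, and it is then generated by any of the three elements which has least value.

By (\ref{fiber}), the points $\xi_{\mathfrak p}$ and $t(\xi_{\mathfrak p})$ have the same residue field. So there are $a,b\in\C[t]$ with $b\notin\mathfrak p$ and $z-a/b\in\mathfrak pV_{\mathfrak p}=\mathfrak p$. Then $b$ divides $a$ and $h$ in $V$, and by $(*)$ we may assume that $z_1:=a/b$ lies in $A$. By (\ref{fiber}) again, the scheme $Z\times_{\A^{n-1}}\Sp V$ has only the points given by $\xi_{\mathfrak q}$, for $\mathfrak q\supset\mathfrak p$. Hence $z\otimes1-1\otimes z_1$ is nilpotent in $\mc O(Z)\otimes_{\C[t]}V$.

We claim that it is nilpotent in $\mc O(Z)\otimes_{\C[t]}A$ after enlarging $T$. This is a finite $A$--module killed by $h$. Choose a presentation matrix containing the columns of $h\cdot\mathrm{Id}$. By $(*)$ we may assume that an entry of least value divides all the others, and we can split off a cyclic summand. Repeating this, we bring the module to the form $\bigoplus A/(b_i)$ with $b_i\mid h$. By $(*)$, any element which vanishes over $V$ then vanishes after a further enlargement. This proves the claim.

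Let $\chi$ be a monic polynomial over $\C[t]$, of degree $k$, with $\chi(z)=0$ on $R$. As a polynomial in $\mu$, the expression $\chi(z_1+\mu h)$ has leading coefficient $h^k$. For general $\mu\in\C$ its value is the least value of its coefficients, so it divides $h^k$ in $V$. Fix such a $\mu$. By $(*)$ we may assume that
\begin{equation}\label{chi}
\chi(z_1+\mu h)\text{ divides }h^k\text{ in }A.
\end{equation}

Let $C$ be a small affine neighborhood of the center of $V$ in $C_0\times_{\A^{n-1}}T$. It is a smooth curve over $T$. Put
\[
g=z-z_1-\mu h.
\]
By the claim, $Z_C\subset\{g=h=0\}$, which gives (\ref{chartdef} (i)). In fact equality holds. The divisor $\{g=0\}$ is \'etale over $T$, while $Z\times_{\A^{n-1}}T$ is finite over $T$, has image $\{h=0\}$, and has a single point over the center. So the two sets agree after henselization at the center, and hence near it. On $\{g=0\}-Z_C$ we therefore have $h\neq0$. There $C\to C_0$ is a local isomorphism, and its image misses $R$ by (\ref{chi}). This gives (\ref{chartdef} (ii)).

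All of this persists when $T$ is enlarged. To obtain (\ref{chartdef} (iii)), embed $X$ in $\A^m$ and let $\mc N$ be the cokernel of $T_X\to\mc O_X^m$. Its pullback to the locus where $t$ is smooth is flat over $\A^{n-1}-t(Z)$. By (\cite{R-G}, 5.2.2), after enlarging $T$ its strict transform $\mc N'$ on $C$ is flat over $T$. The kernel of $\mc O_C^m\to\mc N'$ is then flat over $T$ and torsion free on the fibers, which are smooth curves. So it is locally free. It agrees with $\varphi^*T_{X_\sm}$ outside $Z_C$, and we shrink $C$ to make it free.
\end{proof}

\section{The stack attached to a chart}

A chart may be ramified along divisors. The next construction removes the ramification. Informally, we classify points $x\in X$ together with a lift of $x$ to $C$ modulo a high power of $g$. This is a variant, for a singular target, of Weil restriction along a Cartier divisor (compare \cite{H-K-R}). The equations come from Newton's method, as in \cite{Elk}.

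\begin{prop}\label{local}
Let $(C,\varphi,g)$ be a chart for $X$. Then $\varphi$ factors through a smooth algebraic stack $\mc X_C\to X$, of finite type and with affine diagonal, such that:

\noindent {\rm (i).} The map $\mc X_C\to X$ is representable and \'etale over $X_\sm$.

\noindent {\rm (ii).} The preimage of $\Sing X$ has codimension at least $2$.

\noindent {\rm (iii).} All stabilizers are vector groups.
\end{prop}
\begin{proof}
Let $X\subset\A^m$ be defined by $G=(G_1,\dots,G_l)$, and let $J:\mc O_C^m\to\mc O_C^l$ be the Jacobian matrix of $G$ along $\varphi$. Its kernel is reflexive, and so it is free by (\ref{chartdef} (iii)). Choose a basis $\Lambda:\mc O_C^n\to\mc O_C^m$ of the kernel. Then $d\varphi=\Lambda D$ for a unique $D:T_C\to\mc O_C^n$. On the affine open set $C_g$ the matrix $J$ has constant rank. Choosing splittings there and clearing denominators, we find $e\geq1$ and matrices $\Pi$, $\Theta$ over $\mc O(C)$ with
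\begin{equation}\label{split}
\Pi\Lambda=g^e,\qquad \Lambda\Pi+\Theta J=g^e.
\end{equation}
Put $M=2e+1$. We write $g$ for $g(c)$, where $c$ is a variable point of $C$.

\medskip
\noindent\emph{The atlas.}
On $C_g\times X$ put $y=x-\varphi(c)$, and define vectors $\tau$ and $w$ by
\begin{equation}\label{tau}
\tau=g^{-M-e}\,\Pi y,\qquad w=g^{-2M}\,\Theta Jy.
\end{equation}
By (\ref{split}) we have
\begin{equation}\label{xformula}
x=\varphi(c)+g^M(\Lambda\tau+g^{e+1}w).
\end{equation}
So $(c,\tau,w)$ is a closed embedding of $C_g\times X$ in $C_g\times\A^n\times\A^m$. Let $W$ be its closure in $C\times\A^n\times\A^m$. It is an affine variety of dimension $2n$, and (\ref{xformula}) defines a morphism $x:W\to X$. It contains the section $\tau=w=0$, on which $x=\varphi$.

Write $G(\varphi(c)+g^M\eta)=g^MJ\eta+g^{2M}\Phi(c,\eta)$, where $\Phi$ is polynomial in $\eta$. Then $W$ is contained in the scheme $W'$ defined by
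\[
w=-\Theta\,\Phi(c,\Lambda\tau+g^{e+1}w).
\]
The projection $W'\to C\times\A^n$ is bijective over $\{g=0\}$ and \'etale at every point there. So $W'$ is smooth of dimension $2n$ at these points, and $W=W'$ near each of them which lies in $W$. Thus $W\cap\{g=0\}$ is open and closed in $\{g=0\}\times\A^n$. It contains the zero section, so it is the whole set. We conclude that the smooth locus $W_\sm$ is the union of $C_g\times X_\sm$ and $\{g=0\}\times\A^n$.

Let $c:B\to C$ be a morphism for which $g$ is a nonzerodivisor on $B$. Then the lifts of $c$ to $W$ correspond to the points $x\in X(B)$ satisfying
\begin{equation}\label{points}
x-\varphi(c)\in g^M(\Lambda\mc O_B^n+g^e\mc O_B^m).
\end{equation}
Indeed, the condition is necessary by (\ref{xformula}). If it holds, then $g^{M+e}$ divides $\Pi y$, and $g^{2M}$ divides $Jy$ by the expansion of $G$. So the functions (\ref{tau}) are regular on $B$.

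\medskip
\noindent\emph{The groupoid.}
Let $I$ be the ideal of the diagonal in $C\times C$, whose points we write $(c,c')$. Let $H$ be the spectrum of the ring $\mc O(C\times C)[I/g^M]$ with the element $g(c')/g(c)$ inverted. On schemes where $g$ is a nonzerodivisor, $H$ classifies the pairs $(c,c')$ such that $c\equiv c'$ modulo $g^M$ and $g(c)$, $g(c')$ generate the same ideal. This is an equivalence relation. The scheme $H$ is smooth over $C$: over $C_g$ it is $C_g\times C_g$, and along $g=0$ it has the fiber coordinate $v=(c'-c)/g^M$, computed in \'etale coordinates on $C$. So $H\rightrightarrows C$ is a smooth affine groupoid. Its fiber over a point $c$ with $g(c)=0$ is the additive group $T_cC$.

On $W\times_CH$ we have $\varphi(c')\equiv\varphi(c)+g^M\Lambda Dv$ modulo $g^{2M}$. By (\ref{xformula}),
\[
x-\varphi(c')\equiv g^M\Lambda(\tau-Dv)\pmod{g^{M+e+1}}.
\]
The values of $g$, $\Lambda$ and $\Pi$ at $c$ and at $c'$ are congruent modulo $g^M$. Hence $(c',x)$ satisfies (\ref{points}), and its $\tau$--coordinate is
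\begin{equation}\label{action}
\tau'\equiv\tau-Dv\pmod g.
\end{equation}
Thus $(c,x)\mapsto(c',x)$ defines an action of $H$ on $W$ which preserves $x$ and $W_\sm$. We set
\[
\mc X_C=[W_\sm/H].
\]
This is a smooth stack of dimension $n$ with affine diagonal. It maps to $X$, and the zero section gives the factorization of $\varphi$.

The open substack $g\neq0$ is $X_\sm$. By (\ref{action}), the stabilizer of a point $(c,\tau)$ with $g(c)=0$ is the vector group $\ker D_c$. This proves (iii). The preimage of $\Sing X$ in $W_\sm$ is $Z_C\times\A^n$, which gives (ii). Finally, let $g(c)=0$ and $c\notin Z_C$. Then $\varphi$ is \'etale at $c$, so $\ker D_c=0$. Since $x\equiv\varphi(c)$ modulo $g^2$, the map $x:W\to X$ is smooth at $(c,\tau)$. So over $X_\sm$ the map $\mc X_C\to X$ is smooth of relative dimension $0$ with trivial stabilizers, which is (i).
\end{proof}

\section{Small resolutions and the Minimal Model Program}

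Let $X$ now be any normal variety, and let $\Delta=\sum_i(1-1/b_i)D_i$, where the $D_i$ are distinct prime divisors and the $b_i$ are positive integers. Let $U$ be the locus where $X$ is smooth and $\sum D_i$ has simple normal crossings. Let $\mc U\to U$ be the root stack of order $b_i$ along $D_i$ (\cite{M-O}, 4.1).

\begin{thm}\label{main}
Suppose that $(X,\Delta')$ is klt for some $\Q$--divisor $\Delta'\geq\Delta$. Then there are a smooth irreducible algebraic stack $\mc X$ of finite type, with separated and quasi--compact diagonal, and a morphism $\pi:\mc X\to X$ such that:

\noindent {\rm (i).} The restriction of $\mc X$ to $U$ is $\mc U$.

\noindent {\rm (ii).} The complement of $\mc U$ in $\mc X$ has codimension at least $2$.

\noindent {\rm (iii).} Every valuation of $X$ lifts to $\mc X$. In particular $\pi$ is surjective.

\noindent {\rm (iv).} The stabilizers of the points outside $\mc U$ are vector groups.

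\noindent {\rm (v).} We have $\pi_*\mc O_{\mc X}=\mc O_X$. If $X$ is $\Q$--factorial, then $X$ is the categorical moduli space of $\mc X$, in the sense that every morphism from $\mc X$ to a variety factors uniquely through $\pi$.
\end{thm}
\begin{proof}
We may assume that $\dim X\geq2$, since otherwise $U=X$. Cover $X$ by finitely many affine open sets, and take a small $\Q$--factorialization of each (\cite{Kol}, 1.37). These are isomorphisms over $U$. Cover them by finitely many affine open sets $X'$ on which $rD_i=\operatorname{div}(f_i)$ for some $r>0$ and all $i$. Each pair $(X',\Delta)$ is klt.

Let $\widetilde X$ be the normalization of $X'$ in the field generated by $rb_i$--th roots of the $f_i$. \'Etale locally over $U$, this extracts the $b_i$--th roots of the local equations of the $D_i$. So $\widetilde X|_U$ is \'etale over $\mc U$. In particular $K_{\widetilde X}$ is the pullback of $K_{X'}+\Delta$, and $\widetilde X$ is klt (\cite{K-M}, 5.20). Apply (\ref{unif}) and (\ref{local}) to each $\widetilde X$. Let $\mc X'$ be the disjoint union of $\mc U$ and the finitely many resulting stacks. It is smooth with affine diagonal, and every valuation of $X$ lifts to it. The open substack $\mc X'|_U$ is big, and the map $\mc X'|_U\to\mc U$ is representable, \'etale and surjective.

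It remains to identify the sheets over $\mc U$, which is an instance of the pushout of \cite{Ryd}. Choose a smooth surjection $W\to\mc X'$ with $W$ affine. Put $W^\circ=W|_U$ and
\[
R'=W\times_{\mc X'}W,\qquad R^\circ=W^\circ\times_{\mc U}W^\circ.
\]
The map $R'|_U\to R^\circ$ is a base change of the diagonal of $\mc X'|_U\to\mc U$, so it is an open immersion. Let $R$ be the scheme obtained by gluing $R'$ and $R^\circ$ along $R'|_U$. Two composable arrows lie over the same point of $X$, so both lie in $R^\circ$ or both lie in $R'$. Hence $R\rightrightarrows W$ is a smooth groupoid of finite type over $X$. It is separated over $W\times W$. Indeed $R'$ and $R^\circ$ are separated, and their intersection is closed in $R'\times_{W\times W}R^\circ$, being the graph of $R'|_U\to R^\circ$.

Put $\mc X=[W/R]$. It receives a map from $\mc X'$, it equals $[W^\circ/R^\circ]=\mc U$ over $U$, and it has the same points and stabilizers as $\mc X'$ elsewhere. This proves (i)--(iv), and $\mc X$ is irreducible because $\mc U$ is dense.

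The first part of (v) follows from (i), (ii) and normality. For the second, a morphism from $\mc X$ to a variety $Q$ induces a rational map $X\dashrightarrow Q$, and it suffices to show that this map is regular. Let $x\in X$, choose $w\in W$ over $x$, and let $f$ be a function on an affine neighborhood of the image of $w$ in $Q$. We regard $f$ as a rational function on $X$. Suppose that its divisor of poles contains $x$. As this divisor is $\Q$--Cartier, its preimage in $W$ is a divisor through $w$. The generic points of the preimage lie in $W^\circ$, which is flat over $U$, so $f$ has a pole along it. This is impossible, since $f$ is regular at $w$. Hence $f\in\mc O_{X,x}$.
\end{proof}

\begin{thm}\label{converse}
Suppose that $K_X+\Delta$ is $\Q$--Cartier. Then $(X,\Delta)$ is klt if and only if there is a smooth algebraic stack of finite type over $X$ satisfying {\rm (\ref{main} (i)--(iii))}.
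\end{thm}
\begin{proof}
One direction is (\ref{main}). For the other, let $W$ be a smooth atlas of such a stack and put $n=\dim X$. Working locally on $X$, let $\sigma$ generate $\mc O_X(m(K_X+\Delta))$. It is a regular section of $\omega_{\mc U}^{\otimes m}$. Its pullback is a section of $(\Omega^n_W)^{\otimes m}$ which is regular on a big open set, and hence everywhere.

Let $E$ be a prime divisor on a resolution $Y\to X$, with discrepancy $a$. In local coordinates at a general point of $E=\{t_1=0\}$,
\[
\sigma=(\text{unit})\cdot t_1^{ma}(dt_1\wedge\cdots\wedge dt_n)^{\otimes m}.
\]
The valuation of $E$ lifts to some component of $W$. Let $W'$ be the normalized graph of the rational map from this component to $Y$. It has a point over the generic point of $E$, so some component $E'$ of the pullback of $E$ dominates $E$. Let $e$ be its multiplicity. Since $E'\to E$ is generically smooth, $\sigma$ has order $m(ea+e-1)$ along $E'$. But $\sigma$ is pulled back from $W$, so this order is nonnegative. Thus $a\geq-1+1/e>-1$.
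\end{proof}

\begin{rem}
For $\Delta=0$ this argument applies directly to the charts of (\ref{unif}). So a normal $\Q$--Gorenstein variety $X$ is klt if and only if every valuation of $X$ lifts to a smooth variety, generically finite over $X$, in which no divisor maps to $\Sing X$.
\end{rem}

\begin{cor}\label{mmp}
Let $X_0$ be a smooth projective variety, and let $X_0\dashrightarrow\cdots\dashrightarrow X_r$ be flips and divisorial contractions of its MMP. There is a smooth algebraic stack $\mc X$ of finite type with separated diagonal, containing $X_0$ as a big open set, and there are open substacks $\mc X_i\subset\mc X$ such that $\mc X_i$ is a small resolution of $X_i$ with categorical moduli space $X_i$. Moreover $\operatorname{Pic}(\mc X_i)=\operatorname{Cl}(X_i)$, and $K_{\mc X}|_{\mc X_i}$ corresponds to $K_{X_i}$.
\end{cor}
\begin{proof}
Each $X_i$ is $\Q$--factorial and terminal, so (\ref{main}) with $\Delta=0$ gives $\mc X_i$. The map $X_i\dashrightarrow X_0$ is an open immersion on a big open set $U_i$, which is also a big open substack of $\mc X_i$. Glue each $\mc X_i$ to $X_0$ along $U_i$. The last assertion holds because line bundles on a smooth stack extend uniquely from big open substacks.
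\end{proof}

\begin{rem}\label{last}
The stack $\mc X$ depends on choices, and $\pi$ is in general not separated. For a quotient singularity the construction can produce the bug--eyed cover used in \cite{K-Mc} in place of the canonical stack. Property (\ref{main} (iii)) is weaker than universal closedness, and we prove nothing about the higher direct images of $\pi$. It would be interesting to know whether every klt variety has a small resolution which is universally closed, or one on which a form of Kodaira vanishing holds. The latter would carry the interpretation of Kawamata--Viehweg vanishing in \cite{M-O} over to singular pairs.
\end{rem}

\begin{thebibliography}{99}

\bibitem{A-H-R} J. Alper, J. Hall, and D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020).

\bibitem{Bir} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012).

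\bibitem{C-T} J.-C. Chen and H.-H. Tseng, \emph{klt weak log Fano orbifolds are Campana rationally connected}, arXiv:2611.15191.

\bibitem{Dri} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{Elk} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973).

\bibitem{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math. IH\'ES (1960--1967).

\bibitem{H-K-R} J. Hekking, A. A. Khan, and D. Rydh, \emph{Deformation to the normal bundle and blow-ups via derived Weil restrictions}, arXiv:2511.19412.

\bibitem{K-Mc} S. Keel and J. McKernan, \emph{Rational curves on quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999).

\bibitem{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

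\bibitem{K-M} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem{Lan} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem{M-O} K. Matsuki and M. Olsson, \emph{Kawamata--Viehweg vanishing as Kodaira vanishing for stacks}, Math. Res. Lett. \textbf{12} (2005).

\bibitem{Ols} M. Olsson, \emph{Hom--stacks and restriction of scalars}, Duke Math. J. \textbf{134} (2006).

\bibitem{R-G} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), Part I.

\bibitem{Ryd} D. Rydh, \emph{\'Etale d\'evissage, descent and pushouts of stacks}, J. Algebra \textbf{331} (2011).

\bibitem{Sat} M. Satriano, \emph{Canonical Artin stacks over log smooth schemes}, arXiv:0911.2059.

\bibitem{S-U1} M. Satriano and J. Usatine, \emph{Crepant resolutions of log-terminal singularities via Artin stacks}, arXiv:2304.11355.

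\bibitem{S-U2} M. Satriano and J. Usatine, \emph{Stringy Hodge numbers via crepant resolutions by Artin stacks}, arXiv:2410.23951.

\bibitem{Vis} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. \textbf{97} (1989).

\bibitem{Xu} Z. Xu, \emph{Free rational curves on singular Fano varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
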